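\documentclass[12pt, letterpaper]{amsart}
\usepackage{fullpage, amsmath, amssymb, amsthm, hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\allowdisplaybreaks
\title{On Singular Matrices, Instantaneous Cascades, and the Endpoint Regularity of the Quintic NLS on $\mathbb{T}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the quintic Nonlinear Schr\"odinger equation on $\T$ has a locally Lipschitz flow in a weighted Sobolev space exactly when the weight grows at least like $(\log|k|)^{1/4}$. Below this threshold we prove norm inflation. It occurs, in particular, at every point of the scaling-critical Besov spaces $B^0_{2,q}(\T)$ with $1\le q<\infty$, $q\neq2$. The cause is a cascade which redistributes mass among dyadic scales in arbitrarily short time.
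\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We study the Cauchy problem
\begin{equation}\label{NLS}
\begin{cases}
(i\partial_t+\partial_x^2)u=\sigma|u|^4u,\qquad x\in\T,\\
u(x,0)=u_0(x),
\end{cases}
\end{equation}
in both the defocusing case $\sigma=1$ and the focusing case $\sigma=-1$. Smooth solutions conserve mass and energy. On $\R$ the scaling $u\mapsto\lambda^{1/2}u(\lambda x,\lambda^2t)$ preserves the equation and the $L^2$ norm, and the defocusing problem is globally well-posed in $L^2(\R)$ \cite{DodR}.

On $\T$, Bourgain \cite{B93} proved local well-posedness in $H^s$ for $s>0$. The $I$-method then gave global solutions for $s>\frac49$ \cite{DPST} and $s>\frac25$ \cite{LWX}. For small mass, short-time Strichartz estimates lowered this to $s>\frac13$ \cite{Sch}, to $s>\frac{131}{624}$ in McConnell's work \cite{McC}, and finally to $s>0$ in that of Skouloudis \& Yu \cite{SY}. Dodson \cite{DodT} treats large data for $s>\frac13$.

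What remains of this scale is its endpoint. For $s<0$ there is norm inflation \cite{CK,K19}. At $s=0$ the known obstructions concern only the smoothness of the solution map. It is not $C^5$ on $L^2$ \cite{K14}, and Deng, Fan, Guo, Guo, \& Luo \cite{DFGGL} note that it is not uniformly continuous, in analogy with a theorem of Herr \& Kwak \cite{HK} on $\T^2$. We locate the threshold between $L^2$ and the spaces $H^s$, and show that continuity itself can fail below it.

A \emph{weight} is a nondecreasing $w:[0,\infty)\to[1,\infty)$ with $w(2r)\lesssim w(r)$. With $P_M$ the dyadic projections, put
\[
\|f\|_{B^w_q}=\big\|\big(w(M)\|P_Mf\|_{L^2}\big)_M\big\|_{\ell^q},\qquad H^w=B^w_2,\qquad L(w)=\liminf_{r\to\infty}\frac{w(r)}{(\log r)^{1/4}}.
\]
The choice $w\equiv1$ gives the critical spaces $B^0_{2,q}(\T)$.

\begin{theorem}\label{T1}
Let $w$ be a weight.
\begin{enumerate}
\item[(a)] If $L(w)>0$, then \eqref{NLS} is locally well-posed in $H^w$ for data of any size, and the solution map is locally Lipschitz. Uniqueness holds in the space $Y^w$ of Section \ref{S5}.
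\item[(b)] If $L(w)=0$, then for no $T>0$ and no neighborhood of $0$ in $H^w$ is the solution map, restricted to smooth data, uniformly continuous into $C([0,T];H^w)$.
\end{enumerate}
\end{theorem}

We say that there is \emph{norm inflation at $u_*$ in $X$} if for every $\delta>0$ some smooth solution, on an interval $[0,t]$ with $t<\delta$, satisfies $\|u(0)-u_*\|_X<\delta$ and $\|u(t)\|_X>\delta^{-1}$. This rules out well-posedness in the sense of Hadamard. Our main result is the following.

\begin{theorem}\label{T2}
Let $1\le q\le\infty$ with $q\ne2$.
\begin{enumerate}
\item[(a)] There is norm inflation in $B^0_{2,q}(\T)$ at every trigonometric polynomial, and hence at every point if $q<\infty$.
\item[(b)] For every weight with $L(w)=0$ there is norm inflation at $0$ in $B^w_q$.
\item[(c)] For every $0\le a<\frac14$ there is a weight with $(\log r)^a\lesssim w(r)\lesssim(\log r)^a\log\log r$ for large $r$, such that there is norm inflation at $0$ in $H^w$.
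\end{enumerate}
\end{theorem}

So the exponent $\frac14$ in Theorem \ref{T1}(a) cannot be lowered, even if one asks only for continuity. On $\R$, small solutions keep the frequency envelope of their data. On $\T$ they can lose it at once, as the next theorem shows.

\begin{theorem}\label{T3}
Let $\nu_0,\nu_1$ be mixtures of centered Gaussian measures on $\R$ with the same finite total mass. There are $K_n\to\infty$, $t_n\to0$, and smooth solutions $u_n$ on $[0,t_n]$ such that, weakly,
\[
\sum_k|\widehat u_n(0,k)|^2\delta_{k/K_n}\to\nu_0,\qquad\sum_k|\widehat u_n(t_n,k)|^2\delta_{k/K_n}\to\nu_1.
\]
\end{theorem}

Two questions are left open. Theorem \ref{T1}(a) is local in time. Also, we do not decide whether the solution map has a merely continuous extension to $L^2=B^0_{2,2}$, which is now the only critical space $B^0_{2,q}$ in which this is possible.

Theorem \ref{T1}(a) follows quickly from the weak $L^6$ estimate of \cite{DFGGL}; see also \cite{LY} for the sharp $L^6$ bound. The other results are proved from scratch. Resonances of \eqref{NLS} are singular $2\times2$ integer matrices, and counting them shows that a profile spread over $N$ modes evolves at the rate $\log N$. The limiting equation is a vector version of the continuous resonant equation of \cite{FGH,BGHS,Fen}. A Gaussian profile only changes its phase, which is the effect exploited in \cite{HK}.

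The new step is to place two Gaussians on the residue classes $0$ and $1$ modulo a large prime $p$. They are then coupled with strength $\frac1{p+1}$, and their parameters rotate like two point vortices in the hyperbolic plane. In this way an arbitrarily light Gaussian can change the width of a heavy one by any prescribed factor. We borrow the description of the Strichartz functional by rotations from \cite{Fos,HZ}, its coercivity at Gaussians from \cite{DMR}, and the modulated energy argument from \cite{FGJS}. Nonresonant terms are suppressed by dilating the frequencies, as in \cite{CKSTT}, and by averaging in the Wiener algebra, as in \cite{CDS}.

Section \ref{S2} fixes notation. In Section \ref{S3} we count resonances and derive the limiting system. Section \ref{S4} proves Theorems \ref{T1}(b), \ref{T2} and \ref{T3}, contingent on Proposition \ref{PG}. Section \ref{S5} proves Theorem \ref{T1}(a), and Section \ref{S6} proves Proposition \ref{PG}.

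\section{Notation}\label{S2}
We give $\T=\R/2\pi\Z$ its probability measure and write $f=\sum\widehat f(k)e^{ikx}$. For $M\in2^{\mathbb N}$ the operator $P_M$ restricts to $M/2<|k|\le M$, and $P_1$ restricts to $|k|\le1$. Inner products are linear in the first entry. A solution with smooth data stays smooth as long as its Fourier coefficients stay bounded in $\ell^1$.

Let $\Omega(k_1,\dots,k_6)=\sum_j(-1)^{j+1}k_j^2$. For sequences $f_j$, the resonant operator is
\[
\cR(f_1,\dots,f_5)(k)=\sum_{\substack{k_1-k_2+k_3-k_4+k_5=k\\ \Omega(k_1,\dots,k_5,k)=0}}f_1(k_1)\overline{f_2(k_2)}f_3(k_3)\overline{f_4(k_4)}f_5(k_5).
\]
We abbreviate $\cR(f)=\cR(f,\dots,f)$, and likewise for other operators. We use the norm
\[
\|f\|_N=\sup_kN^{1/2}\langle k/N\rangle^2|f(k)|,\qquad\text{for which }\ \|f\|_{\ell^2}+N^{-1/2}\|f\|_{\ell^1}\lesssim\|f\|_N.
\]

Let $R_\theta$ be the rotation of $\R^3$ by $\theta$ about the axis $(1,1,1)$, and let $\Pi G=\frac1{2\pi}\int_0^{2\pi}G\circ R_\theta\,d\theta$. This is an orthogonal projection on $L^2(\R^3)$. It averages over the circles on which $\sum\xi_j$ and $\sum\xi_j^2$ are constant, so it is unchanged by composition, on either side, with a permutation of the variables. Define $\cT$ by
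\[
\langle\cT(F_1,\dots,F_5),F_6\rangle=\langle\Pi(F_1\otimes F_3\otimes F_5),F_2\otimes F_4\otimes F_6\rangle.
\]
Then $\|\cT(F_1,\dots,F_5)\|_2\le\prod\|F_j\|_2$. For $z=x+iy$ with $x>0$, put
\[
U_zf(\xi)=x^{1/4}e^{-iy\xi^2/2}f(x^{1/2}\xi),\qquad g_z=U_zh_0=(x/\pi)^{1/4}e^{-z\xi^2/2},
\]
where $h_n$ are the normalized Hermite functions. The unitary $U_z^{\otimes3}$ commutes with $\Pi$, and $\cT(g_z)=g_z$.

\section{A Lattice Counting Lemma \& the Limiting System}\label{S3}
Suppose $k_1-k_2+\dots-k_6=0$ and put $d_j=k_j-k_6$. Expanding the squares gives
\begin{equation}\label{det}
\Omega=-2\det X,\qquad X=\begin{pmatrix}d_1&d_4-d_1-d_3\\ d_2-d_1-d_3&d_3\end{pmatrix}.
\end{equation}
Any four of $d_1,\dots,d_5$ are related to $X$ by a unimodular linear map.

Let $\q$ be odd and squarefree. For a matrix $X_0$ modulo $\q$, let $\kappa(X_0)$ be the product over primes $p\mid\q$ of $1$, $\frac1{p+1}$ or $0$, according as $X_0$ has rank $0$, $1$ or $2$ modulo $p$.

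\begin{lemma}\label{Lcount}
Let $N\geq2$. Every cube of side $N$ contains $O(N^2\log N)$ singular integer $2\times2$ matrices. Moreover, if $|\Phi(X)|+|\nabla\Phi(X)|\le\langle X\rangle^{-5}$, then
\[
\sum_{\substack{\det X=0\\X\equiv X_0\ (\q)}}\Phi(X/N)=\frac{\kappa(X_0)}{\zeta(2)\q^2}N^2\log N\int\Phi(X)\,\delta(\det X)\,dX+O_\q(N^2).
\]
\end{lemma}
\begin{proof}
A nonzero singular integer matrix is $ab^{T}$ with $a\in\Z^2$ primitive and $b\in\Z^2$, uniquely up to a common sign. If it lies in a given cube, its columns $b_1a$ and $b_2a$ lie in given squares. Each $a$ therefore accounts for $O((1+N/|a|)^2)$ matrices, and those with $|a|\le N$ contribute $O(N^2\log N)$. The other $a$ contribute $O(1)$ each, and only $O(N^2)$ of them occur, because a nonzero column determines $\pm a$.

For the second claim we may assume $\kappa(X_0)\neq0$. The terms with $|a|>N$ contribute $\lesssim\sum_{|a|>N}(N/|a|)^5\lesssim N^2$. Call $a$ admissible if it spans the column space of $X_0$ modulo each $p\mid\q$ at which the rank is one. The congruence $ab^T\equiv X_0$ forces $a$ to be admissible, and then it confines $b$ to one class modulo $\q$. For $|a|\le N$ the sum over this class is a Riemann sum, equal to
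\[
\frac{N^2}{\q^2|a|^2}\psi\Big(\frac a{|a|}\Big)+O_\q\Big(\frac N{|a|}\Big),\qquad\psi(e)=\int_{\R^2}\Phi(eb^T)\,db.
\]
The errors add up to $O_\q(N^2)$. There are $p+1$ lines in $\mathbb F_p^2$, so the admissible primitive vectors have density $\kappa(X_0)/\zeta(2)$. Since $\psi$ is $C^1$ on the circle, M\"obius inversion gives
\[
\frac12\sum_{\substack{|a|\le N\\ \text{primitive, admissible}}}|a|^{-2}\psi\Big(\frac a{|a|}\Big)=\frac{\kappa(X_0)}{\zeta(2)}\log N\int_0^\pi\psi(\cos\theta,\sin\theta)\,d\theta+O_\q(1).
\]
Polar coordinates in the first column identify the last integral with $\int\Phi\,\delta(\det X)\,dX$.
\end{proof}

For residues with $\alpha_1-\alpha_2+\dots-\alpha_6\equiv0\pmod\q$, write $\kappa(\alpha_1,\dots,\alpha_6)$ for $\kappa$ of the matrix \eqref{det}. Its factor at $p$ is $1$ if the six residues agree modulo $p$, is $\frac1{p+1}$ if they do not but $\Omega\equiv0\pmod p$, and is $0$ otherwise. The \emph{limiting system}, for $F=(F_\alpha)_{\alpha\in\Z/\q\Z}$, is
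\begin{equation}\label{LS}
i\partial_\tau F_\alpha=\cF(F)_\alpha:=\sum_{\alpha_1-\alpha_2+\alpha_3-\alpha_4+\alpha_5=\alpha}\kappa(\alpha_1,\dots,\alpha_5,\alpha)\,\cT(F_{\alpha_1},\dots,F_{\alpha_5}).
\end{equation}
This is an ODE in $L^2$ with Hamiltonian $\frac13\langle\cF(F),F\rangle$. It conserves $\sum\|F_\alpha\|_2^2$, so its solutions are global. Both $\partial_\xi$ and multiplication by $\xi$ act on $\cT$ by a Leibniz rule with signs. By induction and Gronwall's inequality, Schwartz data therefore stay Schwartz. If $F(0)$ is real, then $F(-\tau)=\overline{F(\tau)}$.

We sample profiles by
\[
(\cS_NF)(k)=(\q/N)^{1/2}F_{k\bmod\q}(k/N).
\]

\begin{lemma}\label{Lres}
We have $\|\cR(f_1,\dots,f_5)\|_N\lesssim\log N\prod\|f_j\|_N$. With $c_*=4\sqrt3/\pi$, and uniformly for $F$ in bounded sets of Schwartz functions,
\[
\|\cR(\cS_NF)-c_*\log N\,\cS_N\cF(F)\|_N\lesssim_\q1.
\]
\end{lemma}
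\begin{proof}
In each term of $\cR(f_1,\dots,f_5)(k)$ some $|k_j|\ge|k|/5$, and this factor supplies $N^{-1/2}\langle k/N\rangle^{-2}$. Divide the range of the other four frequencies into cubes of side $N$. By \eqref{det} and Lemma \ref{Lcount}, each cube contains $O(N^2\log N)$ terms. Summing the weights over the cubes gives the first bound.

For the second, fix the residues of $k_1,\dots,k_5$ and let $\xi=k/N$. We apply Lemma \ref{Lcount} to the product $\Phi_\xi(X)$ of the functions $F_{\alpha_j}(\xi+d_j)$, conjugated for even $j$. The alternating sum of the five arguments is $\xi$, so $|\Phi_\xi|+|\nabla\Phi_\xi|\lesssim\langle\xi\rangle^{-2}\langle X\rangle^{-5}$. On $\R^3$, the measure $\delta(\sum\eta_j-\sum\eta_j')\,\delta(|\eta|^2-|\eta'|^2)\,d\eta$ is $\pi/\sqrt3$ times the uniform probability measure on the orbit of $\eta'$. As $\delta(\det X)=2\delta(\Omega)$, we get
\[
\int\Phi_\xi\,\delta(\det X)\,dX=\tfrac{2\pi}{\sqrt3}\cT(F_{\alpha_1},\dots,F_{\alpha_5})(\xi).
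\]
It remains to sum over the residues.
\end{proof}

\begin{proposition}\label{Ptransfer}
Let $F$ be a Schwartz solution of \eqref{LS} and let $T>0$. Let $N$ be large in terms of $F$ and $T$, let $\lambda\ge N^4$ be an integer, and let $0<\varepsilon\le N$. There is a time $t_*\le T/(c_*\varepsilon^4\log N)$, depending only on $N,\lambda,\varepsilon,T$, such that the solution of \eqref{NLS} with
\[
u_0=\varepsilon\sum_k(\cS_NF(0))(k)\,e^{i\lambda kx}
\]
is smooth on $[0,t_*]$ and satisfies
\[
u(t_*)=\varepsilon\sum_kb(k)e^{i\lambda kx},\qquad\|b-\cS_NF(\sigma T)\|_N\lesssim_{F,T}\frac1{\log N}.
\]
\end{proposition}
\begin{proof}
Write $u(x,t)=\lambda^{1/2}W(\lambda x,\lambda^2t)$, so that $W$ also solves \eqref{NLS}. Put $\mu=\varepsilon\lambda^{-1/2}$ and $\widehat W(t,k)=\mu e^{-ik^2t}b(t,k)$. Then $\mu^4N^4\le1$ and
\[
i\partial_tb(k)=\sigma\mu^4\sum_{k_1-k_2+k_3-k_4+k_5=k}e^{-i\Omega t}\,b(k_1)\overline{b(k_2)}b(k_3)\overline{b(k_4)}b(k_5).
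\]
Estimating four factors in $\ell^1$ shows that this five-linear sum has norm $O(N^2)$ with respect to $\|\cdot\|_N$. Let $b_n=b(2\pi n)$. If $\|b_n\|_N\lesssim1$, the solution exists for another period, during which it varies by $O(\mu^4N^2)$. Integration over the period removes the terms with $\Omega\ne0$, so
\[
b_{n+1}=b_n-2\pi i\sigma\mu^4\cR(b_n)+O(\mu^8N^4),
\]
and the error is $O(\mu^4)$.

Put $h=2\pi c_*\mu^4\log N$ and $f_n=\cS_NF(\sigma nh)$ for $nh\le T$. By Taylor's formula and Lemma \ref{Lres}, $f_n$ satisfies the same recursion with error $O(\mu^4+h^2)=O(\mu^4)$. The first bound of Lemma \ref{Lres} now gives
\[
\|b_{n+1}-f_{n+1}\|_N\le(1+Ch)\|b_n-f_n\|_N+C\mu^4
\]
as long as $\|b_n-f_n\|_N\le1$. By induction, $\|b_n-f_n\|_N\lesssim\mu^4/h\lesssim1/\log N$ for $nh\le T$. Take $t_*=2\pi\lambda^{-2}\lfloor T/h\rfloor$.
\end{proof}

Given a large dyadic $K$, we apply this with $N$ the largest dyadic number such that $N^5\le K$, and with $\lambda=K/N$. We call $u$ the solution \emph{at scale $K$}. Note that $\log N\sim\log K$.

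\section{Ill-posedness of Quintic NLS}\label{S4}
The following proposition is proved in Section \ref{S6}.

\begin{proposition}\label{PG}
Let $\eta>0$, and let $m_j,z_j,z_j'>0$ with $z_j\ne z_j'$ for $1\le j\le J$. There are $\q$, $T>0$, distinct residues $\alpha_1,\beta_1,\dots,\alpha_J,\beta_J$, and a solution of \eqref{LS} with the following properties. Initially $F_{\alpha_j}=\sqrt{m_j}\,g_{z_j}$, each $F_{\beta_j}$ is a real centered Gaussian of $L^2$ norm at most $\eta$, and the other components vanish. At time $T$,
\[
\big\||F_{\alpha_j}(T)|-\sqrt{m_j}\,g_{z_j'}\big\|_2\le\eta\qquad(1\le j\le J).
\]
\end{proposition}

These data are real, so $|F_\alpha(-T)|=|F_\alpha(T)|$ and the sign $\sigma$ plays no role.

\begin{proof}[Proof of Theorem \ref{T3}]
Using the product of the two mixing measures, approximate $\nu_0$ and $\nu_1$ weakly by $\sum m_jg_{z_j}^2d\xi$ and $\sum m_jg_{z_j'}^2d\xi$, with the same $m_j$ and with $z_j\neq z_j'$. Take $F$ from Proposition \ref{PG}, and take the solution at scale $K$ with $\varepsilon=1$. As $K\to\infty$ we have $t_*\to0$, and the two spectral measures converge to $\sum_\alpha|F_\alpha(0)|^2d\xi$ and $\sum_\alpha|F_\alpha(T)|^2d\xi$. By conservation of mass, the components other than the $F_{\alpha_j}$ are negligible as $\eta\to0$. A diagonal argument finishes the proof.
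\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(b)]
Take $\q=1$ and $0<\theta<1$. The solutions $e^{-i\tau}g_1$ and $(1+\theta)e^{-i(1+\theta)^4\tau}g_1$ of \eqref{LS} have opposite phases at $\pm T$, where $T=\pi/((1+\theta)^4-1)$. Choose dyadic $K\to\infty$ with $w(K)^4/\log K\to0$, and let $\varepsilon=\delta/w(K)$. Since $w$ is doubling, the two solutions at scale $K$ have data of norm $O(\delta)$ in $H^w$, at distance $O(\theta\delta)$ from each other. At the time $t_*\to0$, the frequencies $K<|k|\le2K$ alone show that their distance is $\gtrsim\delta$. The constants do not depend on $\theta$, which is arbitrary.
\end{proof}

For a positive sequence $\varpi=(\varpi_i)_{i\in\Z}$, define
\[
|F|_{q,\varpi}=\Big\|\Big(\varpi_i^2\sum_\alpha\int_{2^{i-1}<|\xi|\le2^i}|F_\alpha|^2\Big)^{1/2}\Big\|_{\ell^q_i}.
\]
We write $|F|_q$ when $\varpi\equiv1$.

\begin{lemma}\label{Lshell}
Let $K\to\infty$ through dyadic numbers such that $w(K)^4/\log K\to0$ and $w(2^iK)/w(K)\to\varpi_i$ for every $i$. Let $F\neq0$ be a Schwartz solution of \eqref{LS} with real data, and let $T,\delta>0$. For $\varepsilon=\delta/(w(K)|F(0)|_{q,\varpi})$, the solutions at scale $K$ satisfy
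\[
t_*\to0,\qquad\|u(0)\|_{B^w_q}\to\delta,\qquad\liminf\|u(t_*)\|_{B^w_q}\ge\delta\,\frac{|F(T)|_{q,\varpi}}{|F(0)|_{q,\varpi}}.
\]
\end{lemma}
\begin{proof}
The first claim follows from the bound on $t_*$. For fixed $i$, Proposition \ref{Ptransfer} and Riemann sums show that $\varepsilon^{-1}\|P_{2^iK}u\|_2$ converges to the $L^2$ norm of the profile on the $i$th shell, both at time $0$ and at time $t_*$. This gives the last claim. At time $0$ these quantities are $O_B(\min(2^{i/2},2^{-Bi}))$ for every $B$, apart from the zero mode, which is $O(N^{-1/2})$. Also $w(2^iK)/w(K)\le C^{\max(i,0)}$. Dominated convergence gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(b) and (c)]
Let $\gamma_i$ be the mass of $g_1$ on the $i$th shell. The mass of $g_{4^{-j}}$ there is $\gamma_{i-j}$, and $|g_z|_1\lesssim1$ uniformly in $z>0$. We use Proposition \ref{PG} with all $m_j=1$ and with $\eta=c/J$, for a small absolute $c$.

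If $q<2$, take $z_j=1$ and $z_j'=4^{-j}$. Then $|F(0)|_q\lesssim J^{1/2}$. The $j$th Gaussian ends with mass $\gtrsim1$ on the $j$th shell, so $|F(T)|_q\gtrsim J^{1/q}$.

If $q>2$, take $z_j=4^{-j}$ and $z_j'=1$. The initial shell masses $\sum_j\gamma_{i-j}$ are at most $1$ and add up to $J$, so $|F(0)|_q\lesssim J^{1/q}$. On the other hand $|F(T)|_q\gtrsim J^{1/2}$. In both cases,
\begin{equation}\label{ratio}
|F(T)|_q\big/|F(0)|_q\ \text{ can be made arbitrarily large.}
\end{equation}

Now let $L(w)=0$, and take $r\to\infty$ with $w(r)^4/\log r\to0$. Between $r^{1/2}$ and $r$, the function $\log w$ increases by at most $\log\log r$. So there is a block of $\lfloor\sqrt{\log r}\rfloor$ consecutive dyadic scales in this range on which it increases by $o(1)$. With $K$ in the middle of the block, Lemma \ref{Lshell} applies with $\varpi\equiv1$, and \eqref{ratio} proves (b).

For (c), let $(n_l)$ take every positive integer value infinitely often. Choose dyadic $K_l$ with $K_{l+1}\ge K_l^2$ and $2^{n_1+\dots+n_l}\le\log\log K_l$, and set
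\[
w(r)=\log^a(e+r)\prod_l\min\big(2^{n_l},\max(1,r/K_l)\big).
\]
This is a weight of the required size. Along the $l$ with $n_l=n$, Lemma \ref{Lshell} applies with $\varpi_i=\min(2^n,\max(1,2^i))$. Take $J=m_1=z_1=1$, $z_1'=4^{-n}$ and $\eta=c2^{-n}$ in Proposition \ref{PG}. Then $|F(0)|_{2,\varpi}\lesssim1$ and $|F(T)|_{2,\varpi}\gtrsim2^n$, and $n$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(a)]
Let $v_0$ be a trigonometric polynomial. Fix $F$ and $T$ as in \eqref{ratio}, and fix $\varepsilon>0$ so that $\varepsilon|F(0)|_q$ is small and $\varepsilon|F(T)|_q$ is large. For dyadic $N$ and $Q$, take
\[
u_0=v_0+\sum_kb(0,k)e^{i(Q^3k+Q)x},\qquad b(0)=\varepsilon\cS_NF(0),\qquad t_*=\frac T{c_*\varepsilon^4\log N}.
\]
We let $Q\to\infty$ first, and then $N\to\infty$.

For $\mathbf n=(k,\iota,j)\in\Z^3$ put $\omega_{\mathbf n}=Q^3k+Q\iota+j$. The function $u=\sum a_{\mathbf n}(t)e^{i(\omega_{\mathbf n}x-\omega_{\mathbf n}^2t)}$ solves \eqref{NLS} if $a$ solves, in $\ell^1(\Z^3)$,
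\begin{equation}\label{lift}
i\dot a_{\mathbf n}=\sigma\sum_{\mathbf n_1-\mathbf n_2+\mathbf n_3-\mathbf n_4+\mathbf n_5=\mathbf n}e^{-it\Omega(\omega_{\mathbf n_1},\dots,\omega_{\mathbf n_5},\omega_{\mathbf n})}a_{\mathbf n_1}\bar a_{\mathbf n_2}a_{\mathbf n_3}\bar a_{\mathbf n_4}a_{\mathbf n_5}.
\end{equation}
Each phase is a polynomial in $Q$. The \emph{averaged system} keeps the terms for which this polynomial is constant. These are the terms for which the alternating sums of $k^2$, $k\iota$, $kj$, $\iota^2$ and $\iota j$ over the six indices all vanish.

Suppose the averaged system has a continuous $\ell^1$ solution on $[0,t_*]$. Evaluate the discarded terms on it. By the Riemann--Lebesgue lemma and compactness of its range, their integral over $[0,t]$ tends to $0$ in $\ell^1$, uniformly in $t$. The right side of \eqref{lift} is Lipschitz on bounded sets, uniformly in $Q$. By Gronwall's inequality, the solution of \eqref{lift} exists on $[0,t_*]$ for large $Q$ and converges in $\ell^1$ to the averaged one.

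Our data are supported on the points $(0,0,j)$ and $(k,1,0)$. These are exactly the solutions of $\iota^2=\iota$, $k\iota=k$ and $\iota j=0$, so the averaged system preserves this support. Call the two parts $v$ and $b$, and let $m=\|b\|_{\ell^2}^2$. Resonances among four frequencies are trivial, and hence the averaged system reads
\begin{align*}
(i\partial_t+\partial_x^2)v&=\sigma\big(|v|^4v+6m|v|^2v+3(2m^2-\|b\|_{\ell^4}^4)v\big),\\
i\partial_tb&=\sigma\big(\cR(b)-6\|v\|_2^2|b|^2b+(12m\|v\|_2^2+3\|v\|_4^4)b\big).
\end{align*}
Both $m$ and $\|v\|_2$ are conserved. The last term in each equation is removed by a phase rotation, after which the equations decouple. The first then has a solution in the Wiener algebra on an interval independent of $N$. In the second, $\||b|^2b\|_N\le N^{-1}\|b\|_N^3$. So Lemma \ref{Lres} and Gronwall's inequality give a solution on $[0,t_*]$ with
\[
\|e^{i\phi}b(t_*)-\varepsilon\cS_NF(\sigma T)\|_N\lesssim1/\log N
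\]
for some real $\phi$.

The shift by $Q$ changes the dyadic shell of $Q^3k$ only when $k$ is zero or a power of two, and these modes have total $\ell^1$ norm $O(N^{-1/2}\log N)$. The part of $v(t_*)$ at frequencies $\sim Q^3N$ tends to $0$ as $Q\to\infty$. As in Lemma \ref{Lshell}, we conclude that $\|u_0-v_0\|_{B^0_{2,q}}\to\varepsilon|F(0)|_q$ and $\liminf\|u(t_*)\|_{B^0_{2,q}}\ge\varepsilon|F(T)|_q$, while $t_*\to0$.
\end{proof}

\section{Function Spaces \& Multilinear Strichartz Estimates}\label{S5}
We now prove Theorem \ref{T1}(a). Let $w_0(r)=\log^{1/4}(e+r)$, so that $L(w)>0$ means $w\gtrsim w_0$. We use the following result of Deng, Fan, Guo, Guo, \& Luo \cite[Theorem 1.1]{DFGGL}:
\begin{equation}\label{weak}
\|e^{it\partial_x^2}f\|_{L^{6,\infty}([0,2\pi]\times\T)}\lesssim\|f\|_{L^2(\T)}.
\end{equation}

\begin{lemma}\label{Llor}
We have $\|e^{it\partial_x^2}f\|_{L^{6,4}([0,2\pi]\times\T)}\lesssim\|f\|_{H^{w_0}}$.
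\end{lemma}
\begin{proof}
Let $u=e^{it\partial_x^2}f$ with $\|f\|_{H^{w_0}}=1$. We must bound $\sum_{n\in\Z}(2^n|\{|u|>2^n\}|^{1/6})^4$. The terms with $n<4$ are harmless, since the measure is finite. For $n\ge4$ we have $|P_{\le2^n}u|\le2^{n-1}$, so by \eqref{weak} the $n$th term is $\lesssim\|P_{>2^n}f\|_2^4$. With $\beta_l=\|P_{2^l}f\|_2^2$,
\[
\sum_{n\ge4}\|P_{>2^n}f\|_2^4\le\sum_{l,l'}\min(l,l')\beta_l\beta_{l'}\le\Big(\sum_ll^{1/2}\beta_l\Big)^2\lesssim1.\qedhere
\]
\end{proof}

Fix $I=[0,T]\subset[0,2\pi]$. For right-continuous $u$, let $\|u\|_{V^2}$ be the sum of the supremum norm and the $2$-variation of $t\mapsto e^{-it\partial_x^2}u(t)\in L^2$. Set
\[
\|u\|_{Y^w}^2=\sum_Mw(M)^2\|P_Mu\|_{V^2}^2,\qquad Z=L^{6,4}(I\times\T).
\]
For functions with disjoint supports in time, the fourth powers of the $L^{6,\infty}$ and $L^{6,4}$ norms are subadditive up to a constant. So \eqref{weak} and Lemma \ref{Llor} extend to $U^4$ atoms. The embedding $V^2\subset U^4$, valid for functions with values in any Hilbert space \cite{HHK}, then gives
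\begin{equation}\label{emb}
\|u\|_{L^{6,\infty}}\lesssim\|u\|_{V^2},\qquad\|u\|_Z\lesssim\|u\|_{Y^{w_0}}.
\end{equation}
The projections $P_{\le M}$ are uniformly bounded on $Z$, by the theorem of M.~Riesz and interpolation. Write $\mathcal IG(t)=\int_0^te^{i(t-t')\partial_x^2}G(t')\,dt'$.

\begin{proposition}\label{Pmulti}
For every weight $w\gtrsim w_0$,
\[
\|\mathcal I(u_1\bar u_2u_3\bar u_4u_5)\|_{Y^w}\lesssim\sum_{i\ne j}\|u_i\|_{Y^w}\|u_j\|_{Y^{w_0}}\prod_{l\ne i,j}\|u_l\|_Z.
\]
\end{proposition}
\begin{proof}
Dualize the increments in the definition of $V^2$. It suffices to bound the integral of the product against $\sum_Lw(L)\bar z_L$, where $z_L=P_Lz_L$ and $\sum\|z_L\|_{V^2}^2\lesssim1$. We use H\"older's inequality with two factors in $L^{6,\infty}$ and four in $L^{6,4}$.

Decompose the product according to the first index $i$ carrying the largest dyadic frequency $M$. Each term consists of $P_Mu_i$ and four factors $P_{\le M}u_l$ or $P_{<M}u_l$, and only $L\le8M$ contributes.

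The terms with $M/16\le L\le8M$ are bounded by
\[
w(M)\|z_L\|_{V^2}\|P_Mu_i\|_{V^2}\prod_{l\ne i}\|u_l\|_Z.
\]
They are summed by Cauchy--Schwarz.

If $L\le M/32$, another factor $u_j$ must have frequency greater than $M/16$. By orthogonality, $\|\sum_{L\le M/32}w(L)z_L\|_{V^2}\lesssim w(M)$. By \eqref{emb}, these terms are therefore bounded by
\[
\sum_{j\neq i}w(M)\|P_Mu_i\|_{V^2}\sum_{M/16<M'\le M}w_0(M')\|P_{M'}u_j\|_{V^2}\prod_{l\ne i,j}\|u_l\|_Z.
\]
Cauchy--Schwarz in $M$ again completes the sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(a)]
Let $u_*\in H^w$ and $A=1+\|u_*\|_{H^w}$, and let $\delta$ be small in terms of $A$. The norm of $L^{6,4}$ is absolutely continuous. By Lemma \ref{Llor} there is thus $T>0$ such that $\|e^{it\partial_x^2}u_0\|_Z\le\delta$ for all $u_0$ in a small ball about $u_*$.

Consider the continuous functions with $\|u\|_{Y^w}\le2A$ and $\|u\|_Z\le2\delta$, with the metric of $Y^w$. On this set, Proposition \ref{Pmulti} shows that $\mathcal I(|u|^4u)$ has norm $O(A^2\delta^3)$ in $Y^w$, hence in $Z$, and has Lipschitz constant $O(A^2\delta^2)$. It is continuous in time, because each of its dyadic pieces is. The contraction principle gives a solution depending on $u_0$ in a Lipschitz way. The same difference estimate, on short intervals, gives uniqueness in $Y^w$.
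\end{proof}

\section{Gaussian Pairs, Modulation, \& Proof of Proposition \ref{PG}}\label{S6}
First take $\q=p\ge5$ prime, and put $\kappa=\frac1{p+1}$. Suppose $\alpha_1,\dots,\alpha_5\in\{0,1\}$, with alternating sum $n\in\{-2,\dots,3\}$. Then $\Omega=n-n^2$, which vanishes modulo $p$ only for $n\in\{0,1\}$. So \eqref{LS} preserves the support $\{0,1\}$, where it becomes
\begin{equation}\label{pair}
i\partial_\tau F_\alpha=\cT(F_\alpha)+\kappa\,\partial_{\bar F_\alpha}V,\qquad V=3\|\Pi(F_0\otimes F_0\otimes F_1)\|_2^2+3\|\Pi(F_0\otimes F_1\otimes F_1)\|_2^2.
\end{equation}
This system commutes with each $U_z$, preserves evenness, and conserves the two masses $m_\alpha=\|F_\alpha\|_2^2$. Conservation of its Hamiltonian says that
\begin{equation}\label{cons}
\tfrac13\big(D(F_0)+D(F_1)\big)-\kappa V\ \text{ is constant,}\qquad D(f):=\|f\|_2^6-\|\Pi f^{\otimes3}\|_2^2.
\end{equation}
Let $a(\theta)=\frac13(1+2\cos\theta)$ be the diagonal entry of $R_\theta$.

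\subsection{Estimates Near a Gaussian}
\begin{lemma}\label{Lcoer}
Let $r$ be even and orthogonal to $h_0$ and $h_2$, and let $|c|+\|r\|_2\lesssim1$. Then
\[
D(ch_0+r)\ge\tfrac89|c|^4\|r\|_2^2-C\|r\|_2^3,\qquad|\langle\cT(ch_0+r),h_2\rangle|\lesssim\|r\|_2^2.
\]
\end{lemma}
\begin{proof}
We have $\Pi h_0^{\otimes3}=h_0^{\otimes3}$. The generating function of the Hermite functions gives
\[
\langle\Pi(h_n\otimes h_0\otimes h_0),h_l\otimes h_0\otimes h_0\rangle=\frac{\delta_{nl}}{2\pi}\int_0^{2\pi}a(\theta)^n\,d\theta.
\]
For even $n\ge4$ this is at most its value at $n=4$, which is $\frac{19}{81}$. Expanding, we obtain
\[
\|\Pi(ch_0+r)^{\otimes3}\|_2^2\le|c|^6+\tfrac{19}9|c|^4\|r\|_2^2+C\|r\|_2^3.
\]
Since $\|ch_0+r\|_2^6\ge|c|^6+3|c|^4\|r\|_2^2$, the first bound follows. The same two identities show that the terms of order zero and one in $r$ vanish in the second expression.
\end{proof}

\subsection{The Reduced Dynamics}
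For $z_\alpha=x_\alpha+iy_\alpha$ put $\Delta=|z_0-z_1|^2/(4x_0x_1)$. Let $\Psi=g_{z_0}\otimes g_{z_0}\otimes g_{z_1}$. The product $(\Psi\circ R_\theta)\overline\Psi$ is $\pi^{-3/2}x_0x_1^{1/2}$ times a Gaussian whose quadratic form has determinant
\[
x_0\big(x_0x_1+\tfrac14|z_0-z_1|^2(1-a(\theta)^2)\big).
\]
Consequently
\[
\|\Pi\Psi\|_2^2=\varphi(\Delta):=\frac1{2\pi}\int_0^{2\pi}\big(1+(1-a(\theta)^2)\Delta\big)^{-1/2}d\theta,
\]
and
\[
\cV(z_0,z_1):=V(\sqrt{m_0}g_{z_0},\sqrt{m_1}g_{z_1})=3m_0m_1(m_0+m_1)\varphi(\Delta).
\]
The \emph{reduced system}, in the slow time $s=\kappa\tau$, is
\begin{equation}\label{red}
\frac{dz_\alpha}{ds}=\mathcal X_\alpha(z):=-\frac{8ix_\alpha^2}{m_\alpha}\partial_{\bar z_\alpha}\cV=i\omega(\Delta)\sum_{\beta=0,1}\frac{m_\beta}{x_\beta}\big(z_\alpha^2-2iy_\beta z_\alpha-|z_\beta|^2\big),
\end{equation}
where $\omega=-3(m_0+m_1)\varphi'>0$. For the last equality, use $8x_0^2x_1\partial_{\bar z_0}\Delta=(z_0-z_1)(z_0+\bar z_1)$, and note that the term $\beta=\alpha$ vanishes. The first formula for $\mathcal X$ shows that it conserves $\cV$.

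\begin{lemma}\label{Lrot}
Let $\varrho_0,\varrho_1>0$ satisfy $\sum m_\alpha\varrho_\alpha=\sum m_\alpha/\varrho_\alpha=:A$. The solution of \eqref{red} with $z_\alpha(0)=\varrho_\alpha$ is
\[
z_\alpha=\frac{\varrho_\alpha\cos\phi-i\sin\phi}{\cos\phi-i\varrho_\alpha\sin\phi},\qquad\phi=\omega(\Delta)As,\qquad\Delta=\frac{(\varrho_0-\varrho_1)^2}{4\varrho_0\varrho_1}.
\]
In particular $z_\alpha=1/\varrho_\alpha$ at the time $S=\pi/(2\omega(\Delta)A)$.
\end{lemma}
\begin{proof}
These curves satisfy $dz/d\phi=i(z^2-1)$ and keep $\Delta$ constant. Along them,
\[
\frac1x=\frac{\cos^2\phi}\varrho+\varrho\sin^2\phi,\qquad\frac yx=\Big(\varrho-\frac1\varrho\Big)\sin\phi\cos\phi,\qquad\frac{|z|^2}x=\varrho\cos^2\phi+\frac{\sin^2\phi}\varrho.
\]
The sum in \eqref{red} is therefore $A(z_\alpha^2-1)$.
\end{proof}

\subsection{Modulation}
\begin{lemma}\label{Lmod}
Fix $m_0,m_1>0$ and a solution $z^*$ of \eqref{red} on $[0,S]$. For small $\kappa$, the solution of \eqref{pair} with data $\sqrt{m_\alpha}g_{z_\alpha^*(0)}$ satisfies
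\[
\big\||F_\alpha(\tau)|-\sqrt{m_\alpha}\,|g_{z^*_\alpha(\kappa\tau)}|\big\|_2\lesssim\kappa\qquad(0\le\tau\le S/\kappa).
\]
\end{lemma}
\begin{proof}
We omit the index $\alpha$ where possible. Since $\xi^2h_0=2^{-1/2}h_2+\frac12h_0$, a variation $\delta z$ produces
\begin{equation}\label{var}
\delta g_z=-\frac{\delta z}{2\sqrt2\,x}U_zh_2+i\beta g_z,\qquad\beta\in\R.
\end{equation}
By the implicit function theorem we may write
\[
F=U_z(ch_0+r),\qquad r\text{ even},\quad r\perp h_0,h_2,
\]
with $z$ of class $C^1$. This persists as long as $z$ stays near $z^*(\kappa\tau)$ and $\rho:=\|r_0\|_2+\|r_1\|_2$ stays small. We work on the maximal such interval in $[0,S/\kappa]$. Note that $|c|^2=m+O(\rho^2)$.

Differentiate the relations $\langle F,U_zh_2\rangle=0$ and $\langle g_z,U_zh_2\rangle=0$. By \eqref{var},
\[
\langle\dot F,U_zh_2\rangle=-\frac{c\,\dot z}{2\sqrt2\,x}+O(\rho|\dot z|).
\]
By \eqref{pair} and Lemma \ref{Lcoer}, the left side equals
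\[
-i\kappa G+O(\rho^2+\kappa\rho),\qquad G=\big\langle(\partial_{\bar F}V)(c_0g_{z_0},c_1g_{z_1}),U_zh_2\big\rangle.
\]
The functional $V$ is invariant under phase rotations of each component. Hence \eqref{var} also gives $\partial_{\bar z}\cV=-\bar cG/(2\sqrt2\,x)+O(\rho^2)$. Combining these identities,
\begin{equation}\label{modeq}
\dot z=\kappa\mathcal X(z)+O(\rho^2+\kappa\rho).
\end{equation}

Let $e(\tau)=|\cV(z(\tau))-\cV(z(0))|$. The functional $D$ vanishes on the data and is invariant under $U_z$. So \eqref{cons} and Lemma \ref{Lcoer} give $\rho^2\lesssim\kappa(\rho+e)$, that is,
\[
\rho^2\lesssim\kappa^2+\kappa e.
\]
Since $\mathcal X$ conserves $\cV$, equation \eqref{modeq} gives $|\dot e|\lesssim\rho^2+\kappa\rho\lesssim\kappa^2+\kappa e$ almost everywhere. Gronwall's inequality on $[0,S/\kappa]$ yields $e\lesssim\kappa$, and then $\rho\lesssim\kappa$.

The error in \eqref{modeq} is now $O(\kappa^2)$, so $|z(\tau)-z^*(\kappa\tau)|\lesssim\kappa$. For small $\kappa$ these bounds show that the maximal interval is all of $[0,S/\kappa]$, and they imply the claim.
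\end{proof}

\begin{proof}[Proof of Proposition \ref{PG}]
\textbf{Step 1: one pair.} Fix $j$. Let the heavy Gaussian have mass $m=m_j$ and parameter $\varrho_0=(z_j/z_j')^{1/2}\neq1$. Choose $\varrho_1$ on the other side of $1$, and give the light Gaussian the mass
\[
m'=m\,\frac{\varrho_0-\varrho_0^{-1}}{\varrho_1^{-1}-\varrho_1}>0.
\]
Then Lemma \ref{Lrot} applies. After dilation by $U_{\sqrt{z_jz_j'}}$, the heavy parameter moves from $z_j$ to $z_j'$ in slow time $S$.

As $|\log\varrho_1|\to\infty$, we have $m'\to0$ and $\Delta\to\infty$, while $A$ stays bounded. Since $\varphi'(\Delta)\to0$, the time $S$ tends to infinity, and it depends continuously on $\varrho_1$. By the intermediate value theorem, we can choose $\varrho_1$ for each $j$ so that every light mass is at most $\eta^2$ and all $J$ pairs have the same $S$. Fix $p$ so large that the error in Lemma \ref{Lmod} is at most $\eta/2$ for each pair, and put $T=(p+1)S$.

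\textbf{Step 2: decoupling the pairs.} For integers $n_j$ with $\sum n_j=1$, the identity $(\sum n_jt_j)^2=\sum n_jt_j^2$ holds as an identity of polynomials only if one $n_j$ is $1$ and the others vanish. So we can choose distinct integers $t_1,\dots,t_J$ with the following property: if $\Omega(k_1,\dots,k_6)=0$, where $k_1,\dots,k_5\in\{t_j\}$ and $k_6$ is their alternating sum, then $k_6\in\{t_j\}$. The same property holds modulo every large prime $p'$.

Let $\q=pp'$. Define $\alpha_j\equiv0$ and $\beta_j\equiv1$ modulo $p$, with $\alpha_j\equiv\beta_j\equiv t_j$ modulo $p'$. Then \eqref{LS} preserves the support on these $2J$ classes. The terms in which all six residues agree modulo $p'$ form $J$ independent copies of \eqref{pair}. There are at most $(2J)^5$ other terms, and each has coefficient at most $1/(p'+1)$. By Gronwall's inequality in $L^2$, for large $p'$ the solution stays within $\eta/2$ of the $J$ pairs of Step 1 on $[0,T]$.
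\end{proof}

\begin{thebibliography}{99}
\bibitem{B93} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}, Geom. Funct. Anal. 3 (1993).
\bibitem{BGHS} T. Buckmaster, P. Germain, Z. Hani, J. Shatah, \emph{Effective dynamics of the nonlinear Schr\"odinger equation on large domains}, Comm. Pure Appl. Math. 71 (2018).
\bibitem{CDS} R. Carles, E. Dumas, C. Sparber, \emph{Multiphase weakly nonlinear geometric optics for Schr\"odinger equations}, SIAM J. Math. Anal. 42 (2010).
\bibitem{CK} R. Carles, T. Kappeler, \emph{Norm-inflation for periodic NLS equations in negative Sobolev spaces}, arXiv:1507.04218.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).
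\bibitem{DFGGL} Y. Deng, C. Fan, S. Guo, Z. Guo, Y. Luo, \emph{Sharp Strichartz estimates on the one-dimensional torus}, arXiv:2609.18670.
\bibitem{DPST} D. De Silva, N. Pavlovi\'c, G. Staffilani, N. Tzirakis, \emph{Global well-posedness for a periodic nonlinear Schr\"odinger equation in 1D and 2D}, Discrete Contin. Dyn. Syst. 19 (2007).
\bibitem{DodR} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$ critical, nonlinear Schr\"odinger equation when $d=1$}, Amer. J. Math. 138 (2016).
\bibitem{DodT} B. Dodson, \emph{Global well-posedness for the mass-critical nonlinear Schr\"odinger equation on $\T$}, arXiv:2607.02257.
\bibitem{DMR} T. Duyckaerts, F. Merle, S. Roudenko, \emph{Maximizers for the Strichartz norm for small solutions of mass-critical NLS}, Ann. Sc. Norm. Super. Pisa 10 (2011).
\bibitem{FGH} E. Faou, P. Germain, Z. Hani, \emph{The weakly nonlinear large-box limit of the 2D cubic nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. 29 (2016).
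\bibitem{Fen} J. Fennell, \emph{Resonant Hamiltonian systems associated to the one-dimensional nonlinear Schr\"odinger equation with harmonic trapping}, arXiv:1804.08190.
\bibitem{Fos} D. Foschi, \emph{Maximizers for the Strichartz inequality}, J. Eur. Math. Soc. 9 (2007).
\bibitem{FGJS} J. Fr\"ohlich, S. Gustafson, B. L. G. Jonsson, I. M. Sigal, \emph{Solitary wave dynamics in an external potential}, Comm. Math. Phys. 250 (2004).
\bibitem{HHK} M. Hadac, S. Herr, H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e C 26 (2009).
\bibitem{HK} S. Herr, B. Kwak, \emph{Global well-posedness of the cubic nonlinear Schr\"odinger equation on $\T^2$}, Invent. Math. (2026).
\bibitem{HZ} D. Hundertmark, V. Zharnitsky, \emph{On sharp Strichartz inequalities in low dimensions}, Int. Math. Res. Not. (2006).
\bibitem{K14} N. Kishimoto, \emph{Remark on the periodic mass critical nonlinear Schr\"odinger equation}, Proc. Amer. Math. Soc. 142 (2014).
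\bibitem{K19} N. Kishimoto, \emph{A remark on norm inflation for nonlinear Schr\"odinger equations}, Commun. Pure Appl. Anal. 18 (2019).
\bibitem{LWX} Y. Li, Y. Wu, G. Xu, \emph{Global well-posedness for the mass-critical nonlinear Schr\"odinger equation on $\T$}, J. Differential Equations 250 (2011).
\bibitem{LY} Z. K. Li, P.-L. Yung, \emph{An improved high-low method for the parabola}, arXiv:2609.33949.
\bibitem{McC} R. McConnell, \emph{On lattice points, short-time estimates, and global well-posedness of the quintic NLS on $\T$}, arXiv preprint (2023).
\bibitem{Sch} R. Schippa, \emph{Improved global well-posedness for mass-critical nonlinear Schr\"odinger equations on tori}, J. Differential Equations (2024).
\bibitem{SY} N. Skouloudis, J. Yu, \emph{Strichartz estimates and small-mass global well-posedness for the periodic quintic NLS in 1D}, arXiv:2606.00389.
\end{thebibliography}
\end{document}
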